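\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Stable anisotropic minimal hypersurfaces in $\R^4$]{Stable anisotropic minimal hypersurfaces in $\R^4$: a $C^0$ Bernstein theorem and the sharp ellipticity threshold for cones}
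\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how close an elliptic parametric integrand must be to the area integrand for its stable hypersurfaces in $\R^4$ to be flat. For every bound on the ellipticity ratio, we prove that complete two-sided stable immersed hypersurfaces are flat once the integrand is close enough to area in the uniform norm. No derivative of the perturbation is assumed to be small. Singular hypersurfaces behave differently. We show that every stable cone in $\R^4$ with smooth closed link is flat if the ellipticity ratio is at most $8$, and that the constant $8$ is optimal, even among integrands arbitrarily close to area in $C^{1,\beta}$ for any $\beta<1$. More generally, in every dimension the cone over any closed two-sided minimal hypersurface of the sphere is strictly stable for such an integrand. In particular, stable anisotropic cones in $\R^4$ have embedded links of every positive genus.
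\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

\subsection{Background and motivation}

An \emph{elliptic integrand} on $\R^{n+1}$ is a smooth, positively $1$-homogeneous function $F:\R^{n+1}\setminus\{0\}\to(0,\infty)$ such that
\[
 B(\nu):=D^2F(\nu)|_{\nu^\perp}
\]
is positive definite for every $\nu\in\Sph^n$. Its \emph{ellipticity ratio} is
\[
 \Lambda(F)=\frac{\max_{\nu\in\Sph^n}\lambda_{\max}(B(\nu))}{\min_{\nu\in\Sph^n}\lambda_{\min}(B(\nu))}.
\]
Let $M^n\to\R^{n+1}$ be a connected two-sided immersed hypersurface with unit normal $\nu$ and shape operator $S=d\nu$. It is \emph{$F$-minimal}, that is, critical for $\int_MF(\nu)$, if $\tr(BS)=0$. It is then called \emph{stable} if
\begin{equation}\label{eq:Q}
 Q_F(\varphi):=\int_M\ip{B\nabla\varphi}{\nabla\varphi}-\tr(BS^2)\varphi^2\geq0
 \qquad\text{for all }\varphi\in C_c^\infty(M).
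\end{equation}
The area integrand $F(\nu)=|\nu|$ has $B=\Id$, and we denote its form by $Q_0$.

For the area integrand, Almgren \cite{Almgren} proved that stable cones in $\R^4$ are flat, and Simons \cite{Simons} extended this up to $\R^7$. Complete two-sided stable minimal hypersurfaces are flat in $\R^3$ by do Carmo--Peng \cite{dCP}, Fischer-Colbrie--Schoen \cite{FCS} and Pogorelov \cite{Pogorelov}, and in $\R^4$ by Chodosh--Li \cite{CL}.

For general elliptic integrands both conclusions fail in $\R^4$. Morgan \cite{Morgan} found an integrand for which the cone over the Clifford torus is minimizing. Mooney--Yang \cite{MY} proved the minimality of this cone, for suitable integrands, by foliating its complement with smooth minimizers. The positive results are perturbative. Those of Schoen--Simon--Almgren \cite{SSA}, Simon \cite{Simon} and Winklmann \cite{Winklmann} assume that the difference from area is small together with its second and higher derivatives. The work closest to ours is that of Chodosh--Li \cite{CLaniso}. With effective constants, they proved that complete two-sided stable hypersurfaces in $\R^4$ have cubic volume growth when $F$ is $C^2$-close to area, and are flat when $F$ is $C^4$-close to area.

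These results leave the following question.

\medskip
\noindent\textbf{Question.} How close to area, and in which sense, must an integrand be for the stable Bernstein theorem and Almgren's cone theorem to hold in $\R^4$?
\medskip

Since \eqref{eq:Q} depends on $D^2F$, one might expect $C^2$-closeness to be the natural hypothesis for both statements. We show that they require different hypotheses. Under any fixed bound on $\Lambda(F)$, the Bernstein theorem needs only closeness in $C^0$. The cone theorem can fail under that hypothesis, but it holds without any closeness assumption up to an exact value of $\Lambda(F)$.

\subsection{The stable Bernstein theorem under uniform closeness}

\begin{theorem}\label{thm:bernstein}
Let $n\in\{2,3\}$. For every $\Lambda\geq1$ there is $\varepsilon=\varepsilon(\Lambda)>0$ with the following property. If $F$ is an elliptic integrand on $\R^{n+1}$ satisfying
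\begin{equation}\label{eq:hyp}
 \Lambda(F)\leq\Lambda,\qquad \sup_{\Sph^n}|F-1|\leq\varepsilon,
\end{equation}
then every complete, connected, two-sided, stable $F$-minimal immersed hypersurface in $\R^{n+1}$ is a hyperplane.
\end{theorem}

The integrand need not be even. We assume no embeddedness, properness, volume growth or curvature bound. The number $\Lambda$ may be arbitrarily large, so $D^2F$ may be far from the Hessian of $|\nu|$.

\subsection{The sharp threshold for stable cones}

Let $n\geq3$, and let $X:\Sigma^{n-1}\to\Sph^n$ be a smooth two-sided immersion of a closed connected manifold. The \emph{cone} $C(\Sigma)$ is the immersion $(r,y)\mapsto rX(y)$ of $(0,\infty)\times\Sigma$, and $\Sigma$ is its \emph{link}. Stability refers to test functions with compact support in $(0,\infty)\times\Sigma$. The cone is \emph{strictly stable} if $Q_F(\varphi)\geq c\int r^{-2}\varphi^2$ for some $c>0$ and all such $\varphi$.

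\begin{theorem}[Sharp ellipticity threshold]\label{thm:threshold}
Let $F$ be an elliptic integrand on $\R^4$.
\begin{enumerate}
\item If $\Lambda(F)\leq8$, then every stable $F$-minimal cone is a hyperplane.
\item The link of a nonflat stable $F$-minimal cone has genus $g\geq1$, and its area satisfies
\begin{equation}\label{eq:genus}
 32\pi(g-1)\leq(\Lambda(F)-8)\,|\Sigma|.
\end{equation}
\end{enumerate}
The constant $8$ is sharp. For every $\Lambda>8$ there is an even elliptic integrand with $\Lambda(F)<\Lambda$ for which the cone over the Clifford torus is $F$-minimal and strictly stable.
\end{theorem}

Sharpness comes from a construction that applies to every minimal link. For a minimal immersion $X:\Sigma^{n-1}\to\Sph^n$, put
\begin{equation}\label{eq:lambda}
 \lambda(\Sigma)=\sup_{f\neq0}\frac{\int_\Sigma|S|^2f^2-|\nabla f|^2}{\int_\Sigma f^2}.
\end{equation}

\begin{theorem}[Realization of minimal links]\label{thm:realization}
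Let $n\geq3$, and let $X:\Sigma^{n-1}\to\Sph^n$ be a closed connected two-sided minimal immersion. For every
\[
 \Lambda>\max\Bigl\{1,\frac{4\lambda(\Sigma)}{(n-2)^2}\Bigr\},\qquad 1\leq p<\infty,\qquad\varepsilon>0,
\]
there is an even elliptic integrand $F$ with
\[
 \Lambda(F)<\Lambda,\qquad\|F-1\|_{W^{2,p}(\Sph^n)}<\varepsilon,
\]
for which $C(\Sigma)$ is $F$-minimal and strictly stable.
\end{theorem}

By Sobolev embedding, these integrands can be taken arbitrarily close to area in $C^{1,\beta}$ for any $\beta<1$. Lawson \cite{Lawson} constructed closed embedded minimal surfaces of every genus in $\Sph^3$, so Theorems \ref{thm:threshold} and \ref{thm:realization} determine the possible topological types of links.

\begin{corollary}\label{cor:topology}
A closed orientable surface occurs as the embedded link of a nonflat stable cone for some elliptic integrand on $\R^4$ if and only if it has positive genus.
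\end{corollary}

Theorems \ref{thm:bernstein} and \ref{thm:realization} can apply to the same integrand, with the following consequence.

\begin{corollary}\label{cor:curvature}
Let $F$ satisfy \eqref{eq:hyp} on $\R^4$. There is $C=C(F)$ such that every compact two-sided stable $F$-minimal immersed hypersurface with boundary satisfies
\begin{equation}\label{eq:curvature}
 |S|(q)\dist_M(q,\partial M)\leq C\qquad\text{for all }q\in M.
\end{equation}
In particular, for every positive genus there is a strictly stable anisotropic cone in $\R^4$, with embedded link of that genus, which is not a local Hausdorff limit in the unit ball of smooth properly embedded stable hypersurfaces for the same integrand.
\end{corollary}

\begin{remark}\label{rem:scope}
The constant $\varepsilon(\Lambda)$ comes from compactness and, unlike the constants in \cite{CLaniso}, is not effective. We do not know whether it can be chosen independent of $\Lambda$. We do not claim that the cones of Theorem \ref{thm:realization} are minimizing. For minimal products of two spheres, $\lambda(\Sigma)=n-1$. Thus nonflat stable cones exist in $\R^5$, $\R^6$ and $\R^7$ above the ratios $3$, $16/9$ and $5/4$, respectively, but we prove optimality only in $\R^4$.
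\end{remark}

\subsection{Outline of the proofs}

Theorem \ref{thm:bernstein} is proved by contradiction and blow-up, in the tradition of the curvature estimates of White \cite{White}. The coefficients $D^2F$ have no uniform modulus of continuity, so we normalize the oscillation of the normal instead of the curvature. The De Giorgi--Nash estimate then gives a $C^1$ limit, which is a complete nonflat minimal hypersurface.

The main point is that stability survives in this limit, although neither $D^2F$ nor the curvature is known to converge strongly. For a variation field $V=\varphi\nu+\xi$ with $\xi$ tangential, the Hessian $D^2F$ enters the second variation only through $\nabla\varphi-S\xi$. When $S$ is invertible, we can choose $\xi$ to cancel this term. This is the classical parametrization by the Gauss map, in which $\varphi$ is the variation of the support function. The remaining terms involve only $DF$, which converges by convexity. In general we obtain stability up to an error supported on $\ker S$, see Proposition \ref{prop:limit}. In $\R^4$, a limit with $\det S\equiv0$ is a cylinder by a theorem of Dajczer--Kasioumis--Savas-Halilaj--Vlachos \cite{DKSV}. A long cutoff along its rulings removes the error.

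On a cone, $\ker S$ contains the radial direction, and Hardy's inequality prevents the error from being removed. To prove Theorem \ref{thm:realization}, we increase $D^2F$ in the directions normal to the Gauss image. The change is confined to a thin neighborhood of the regular part of that image. It preserves $F$-minimality and the potential in \eqref{eq:Q}, and it increases the Hardy term. The stabilizing effect of a large second derivative of the integrand is already present in the symmetric examples of \cite{Morgan,MY}. Our construction uses no symmetry and keeps precise control of the ellipticity ratio.

The inequality \eqref{eq:genus} follows Almgren's scheme \cite{Almgren}, which combines radial test functions, the Gauss--Bonnet theorem and a Hopf-type count of umbilics. At the endpoint $\Lambda(F)=8$ we need a further argument, based on the convexity of $F-|\cdot|$ after normalization.

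\subsection{Organization of the paper}

Section \ref{sec:variation} isolates the dependence of the second variation on $D^2F$. Section \ref{sec:bernstein} contains the proof of Theorem \ref{thm:bernstein}. The rigidity assertions of Theorem \ref{thm:threshold} are proved in Section \ref{sec:cones}. In Section \ref{sec:construction} we prove Theorem \ref{thm:realization}, the sharpness of the constant $8$, and Corollary \ref{cor:curvature}.

\section{Integrands and the second variation}\label{sec:variation}

This section records what uniform closeness implies about the derivatives of an integrand. We then rewrite the second variation in a form suited to $C^1$ convergence.

\subsection{Uniformly close integrands}

If $f=F|_{\Sph^n}$, homogeneity gives
\begin{equation}\label{eq:B}
 B=\Hess_{\Sph^n}f+f\Id,\qquad D^2F(\nu)\nu=0.
\end{equation}
In particular, $F$ extends to a convex function on $\R^{n+1}$.

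\begin{lemma}\label{lem:integrands}
Suppose that $\Lambda(F_k)\leq\Lambda$ and $\varepsilon_k:=\sup_{\Sph^n}|F_k-1|\to0$. Then $B_k\leq(1+\varepsilon_k)\Lambda\Id$, and $DF_k(\nu)\to\nu$ uniformly on $\Sph^n$.
\end{lemma}

\begin{proof}
By \eqref{eq:B}, $\tr B_k$ and $nF_k$ have the same average on $\Sph^n$. Hence $\lambda_{\min}(B_k)\leq1+\varepsilon_k$ at some point, which gives the first assertion. The convex functions $F_k$ converge locally uniformly to $|\cdot|$, which is $C^1$ away from the origin. Their gradients therefore converge locally uniformly there.
\end{proof}

\subsection{Variations with a tangential component}

For an immersion $X:M^n\to\R^{n+1}$, write $N[X]=*(\partial_1X\wedge\dots\wedge\partial_nX)$ in local coordinates, oriented so that $N[X]$ is a positive multiple of $\nu$. The energy density is $F(N[X])\,dx$. Given a compactly supported $C^1$ map $V:M\to\R^{n+1}$, define
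\[
 W[X,V]=\sum_{i=1}^n\ip{D_{e_i}V}{\nu}e_i,\qquad
 Z[X,V]=\frac1{|N[X]|}\frac{d^2}{dt^2}\Big|_{t=0}N[X+tV],
\]
where $e_1,\dots,e_n$ is an orthonormal tangent frame. Both are independent of the coordinates and are continuous functions of $dX$ and $dV$. If $V=\varphi\nu+\xi$ with $\xi$ tangential, then
\begin{equation}\label{eq:W}
 W[X,V]=\nabla\varphi-S\xi.
\end{equation}

\begin{lemma}\label{lem:second}
If $X$ is $F$-minimal, then every compactly supported $C^1$ map $V$ satisfies
\begin{equation}\label{eq:second}
 Q_F(\ip V\nu)=\int_M\ip{B\,W[X,V]}{W[X,V]}+\ip{DF(\nu)}{Z[X,V]}.
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in the $C^1$ norm of $V$, so we may take $V$ smooth. At a critical point, the second derivative of the energy along $X+tV$ depends only on the normal component of $V$ and equals $Q_F(\ip V\nu)$. On the other hand,
\[
 \frac{d}{dt}\Big|_{t=0}N[X+tV]=|N[X]|\bigl((\Div_MV)\nu-W[X,V]\bigr).
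\]
Differentiating $F(N[X+tV])$ twice and using $D^2F(\nu)\nu=0$ gives \eqref{eq:second}.
\end{proof}

\section{Compactness and the stable Bernstein theorem}\label{sec:bernstein}

We extract a minimal limit from a sequence of counterexamples in Subsection \ref{sub:blowup} and determine its stability properties in Subsection \ref{sub:stability}. In these two subsections $n\geq2$ is arbitrary, $F_k$ is a sequence as in Lemma \ref{lem:integrands}, and $X_k:M_k\to\R^{n+1}$ is a complete, connected, two-sided, nonflat, stable $F_k$-minimal immersion.

\subsection{Blow-up at the scale of the normal}\label{sub:blowup}

If an $F$-minimal hypersurface is the graph of $u$ with $|Du|\leq1$ in some orthonormal coordinates, then
\begin{equation}\label{eq:graph}
 \sum_{i=1}^n\partial_i\bigl(F_i(-Du,1)\bigr)=0,\qquad
 \sum_{i,j=1}^n\partial_i\bigl(F_{ij}(-Du,1)\,\partial_j\partial_lu\bigr)=0,
\end{equation}
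where subscripts on $F$ denote partial derivatives. The second equation is uniformly elliptic, with ratio controlled by $\Lambda(F)$. The De Giorgi--Nash theorem \cite[Theorem 8.24]{GT} gives scale-invariant interior $C^\alpha$ estimates for $Du$, with constants and exponent depending only on $n$ and $\Lambda(F)$. In particular, an entire solution with $|Du|\leq1$ is affine.

\begin{proposition}\label{prop:blowup}
After translating, dilating and passing to a subsequence, there is a complete, connected, two-sided, nonflat minimal immersion $X:M\to\R^{n+1}$ with bounded second fundamental form and the following property. For each relatively compact open set $U\subset M$ and all large $k$, there are $C^1$ embeddings $\Phi_k:U\to M_k$ such that $X_k\circ\Phi_k\to X$ in $C^1(U)$ and $\nu_k\circ\Phi_k\to\nu$ uniformly.
\end{proposition}

\begin{proof}
For $q\in M_k$, let
\[
 \rho_k(q)=\sup\bigl\{r>0:|\nu_k-\nu_k(q)|\leq\tfrac1{10}\text{ on the intrinsic ball }B_r(q)\bigr\}.
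\]
If $\rho_k(q)=\infty$, completeness makes the projection to the tangent plane at $q$ a covering. Then $M_k$ is an entire graph of slope less than $1$, and so is flat. Hence $\rho_k$ is finite. By smoothness, it has a positive lower bound on each compact subset of $M_k$.

There is a point $p_k$ such that
\begin{equation}\label{eq:pick}
 \rho_k\geq\tfrac12\rho_k(p_k)\qquad\text{on }B_{k\rho_k(p_k)}(p_k).
\end{equation}
Otherwise we could choose points $q_j$ successively with $\rho_k(q_{j+1})<\rho_k(q_j)/2$ and $\dist(q_j,q_{j+1})<k\rho_k(q_j)$. This sequence would converge while $\rho_k(q_j)\to0$, which is impossible. Translate and dilate so that $X_k(p_k)=0$ and $\rho_k(p_k)=1$. There is then $q_k\in\overline{B_1(p_k)}$ with
\begin{equation}\label{eq:nonflat}
 |\nu_k(q_k)-\nu_k(p_k)|=\tfrac1{10}.
\end{equation}

By \eqref{eq:pick}, each point of $B_k(p_k)$ has a neighborhood which is a graph of slope less than $1$ over the disk of radius $1/4$ in its tangent plane. On the disks of radius $1/5$, these graphs have uniform $C^{1,\alpha}$ bounds. They provide charts of a fixed size with uniformly $C^{1,\alpha}$ transition maps and uniformly $C^\alpha$ metrics. The usual diagonal argument, as in \cite[proof of Theorem 11.3.6]{Petersen}, gives a complete connected pointed limit manifold $M$ and an immersion $X$, with $C^1$ convergence of the graphs and uniform convergence of the normals.

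By Lemma \ref{lem:integrands}, the first equation in \eqref{eq:graph} passes to the limit and becomes the minimal surface equation. Thus $X$ is real analytic and minimal. Interior estimates on the disks of fixed size bound its second fundamental form. It is nonflat by \eqref{eq:nonflat}.

Finally, given $y\in U$, take a point of $M_k$ close to $y$ under the pointed convergence. For large $k$, the graph centered at that point meets a short normal segment through $X(y)$ exactly once, and transversally. Let $\Phi_k(y)$ be this point of the graph. The definition does not depend on the nearby center, because the graphs agree on their overlaps. Then $X_k\circ\Phi_k=X+w_k\nu$ with $w_k\to0$ in $C^1$. The map $\Phi_k$ is a diffeomorphism on balls of a fixed radius and changes distances on $U$ by $o(1)$, so it is an embedding for large $k$.
\end{proof}

\subsection{Stability of the limit}\label{sub:stability}

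Let $\Pi$ be the pointwise orthogonal projection of $TM$ onto $\ker S$. It is a bounded measurable field of endomorphisms.

\begin{proposition}\label{prop:limit}
The limit in Proposition \ref{prop:blowup} satisfies
\begin{equation}\label{eq:limit}
 Q_0(\varphi)+(\Lambda-1)\int_M|\Pi\nabla\varphi|^2\geq0\qquad\text{for all }\varphi\in C_c^\infty(M).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\varphi$ and a smooth compactly supported tangent field $\xi$, and let $V=\varphi\nu+\xi$. Choose a relatively compact open set $U$ containing $\supp V$, and extend $V_k=V\circ\Phi_k^{-1}$ by zero. Stability of $M_k$, together with Lemmas \ref{lem:integrands} and \ref{lem:second}, gives
\[
 0\leq\int_{M_k}(1+\varepsilon_k)\Lambda\,|W[X_k,V_k]|^2+\ip{DF_k(\nu_k)}{Z[X_k,V_k]}.
\]
After pulling back by $\Phi_k$, the integrand and volume density involve only $d(X_k\circ\Phi_k)$, $dV$ and $DF_k$. They converge uniformly, and hence
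\[
 0\leq\int_M\Lambda|W[X,V]|^2+\ip\nu{Z[X,V]}.
\]
Lemma \ref{lem:second} for the area integrand and \eqref{eq:W} turn this into
\begin{equation}\label{eq:xi}
 0\leq Q_0(\varphi)+(\Lambda-1)\int_M|\nabla\varphi-S\xi|^2.
\end{equation}

Since $S$ is symmetric, an $L^2$ tangent field is orthogonal to all the fields $S\xi$ precisely when it lies in $\ker S$ almost everywhere. The $L^2$ closure of these fields is therefore the kernel of $\Pi$. Taking the infimum over $\xi$ in \eqref{eq:xi} proves \eqref{eq:limit}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:bernstein}}

We use the following two results for the area functional.

\begin{theorem}[\cite{dCP,FCS,Pogorelov,CL}]\label{thm:isotropic}
A complete connected two-sided stable minimal immersed hypersurface in $\R^3$ or $\R^4$ is a hyperplane.
\end{theorem}

\begin{theorem}[\cite{DKSV}]\label{thm:splitting}
Let $M^m$ be a complete minimal immersed submanifold of Euclidean space whose scalar curvature is bounded below. If its index of relative nullity is at least $m-2$ at every point, then it is a cylinder over a minimal surface.
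\end{theorem}

For a hypersurface, the index of relative nullity is $\dim\ker S$.

\begin{proof}[Proof of Theorem \ref{thm:bernstein}]
If the assertion fails for some $\Lambda$, there are sequences $F_k$ and $M_k$ as at the beginning of this section. Let $M$ be the nonflat limit from Proposition \ref{prop:blowup}. The function $\det S$ is real analytic on $M$.

If $\det S\not\equiv0$, then $\Pi=0$ almost everywhere. Proposition \ref{prop:limit} shows that $M$ is stable, contrary to Theorem \ref{thm:isotropic}.

Suppose that $\det S\equiv0$. If $n=2$, then $\tr S=0$ gives $S\equiv0$, which is impossible. If $n=3$, Theorem \ref{thm:splitting} applies because $|S|$ is bounded. Thus a constant unit vector $e$ is everywhere tangent to $M$. Its flow identifies $M$ with $L\times\R$, where $L=\{\ip Xe=0\}$ is a complete connected two-sided nonflat minimal surface in $e^\perp$. The curvature of $L$ is nonzero almost everywhere, so $\ker S=\R e$ almost everywhere.

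Take $f\in C_c^\infty(L)$ and $\gamma\in C_c^\infty(\R)$ with $\int\gamma^2=1$. Applying \eqref{eq:limit} to $\varphi(y,s)=T^{-1/2}f(y)\gamma(s/T)$ gives
\[
 \int_L\bigl(|\nabla f|^2-|S_L|^2f^2\bigr)+\frac\Lambda{T^2}\int_\R(\gamma')^2\int_Lf^2\geq0.
\]
Letting $T\to\infty$, we find that $L$ is stable. This again contradicts Theorem \ref{thm:isotropic}.
\end{proof}

\section{Rigidity of stable cones}\label{sec:cones}

We first express the stability form of a cone on its link. For cones in $\R^4$, we then count the umbilics of the link and prove the rigidity assertions of Theorem \ref{thm:threshold}.

\subsection{The stability form on the link}

Along a link $X:\Sigma^{n-1}\to\Sph^n$ we have $\nu^\perp=\R X\oplus T\Sigma$. We write $S$ for the shape operator of the link, extended by $SX=0$, and $B_T$ for the restriction of the quadratic form $B$ to $T\Sigma$. The cone has shape operator $r^{-1}S$, so it is $F$-minimal if and only if $\tr(B_TS)=0$.

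Put $\mu=(n-2)/2$, $t=\log r$ and $\varphi=r^{-\mu}\psi(t,y)$. The volume element is $r^n\,dt\,dA$, and $\nabla\varphi=r^{-n/2}v_\psi$ with
\[
 v_\psi=\nabla_\Sigma\psi+(\psi_t-\mu\psi)X.
\]
Consequently,
\begin{equation}\label{eq:coneQ}
 Q_F(\varphi)=\int_\R\int_\Sigma\ip{Bv_\psi}{v_\psi}-\tr(B_TS^2)\psi^2,\qquad
 \int_{C(\Sigma)}\frac{\varphi^2}{r^2}=\int_\R\int_\Sigma\psi^2.
\end{equation}
Taking $\psi=T^{-1/2}\gamma(t/T)$ and letting $T\to\infty$, we see that every stable cone satisfies
\begin{equation}\label{eq:radial}
 \int_\Sigma\tr(B_TS^2)\leq\mu^2\int_\Sigma\ip{BX}X.
\end{equation}

\subsection{Umbilics of the link}

For the rest of this section $n=3$. The link is orientable because it is two-sided. The following form of Hopf's argument replaces the holomorphic quadratic differential used for the area functional.

\begin{lemma}\label{lem:umbilic}
Let $C(\Sigma)\subset\R^4$ be a nonflat $F$-minimal cone. Then $S$ has finitely many zeros, $\det S<0$ away from them, and $\Sigma$ has genus $g\geq1$. If $g=1$, then $S$ has no zeros.
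\end{lemma}

\begin{proof}
Since $B_T>0$ and $\tr(B_TS)=0$, at each point either $S=0$ or $\det S<0$.

Fix $p\in\Sigma$ and choose orthonormal coordinates with $X(p)=e_3$ and $\nu(p)=e_4$. The sheet of the cone through $p$ is locally the graph of
\[
 w(y_1,y_2,y_3)=y_3\,u(y_1/y_3,y_2/y_3),\qquad u(0)=0,\quad Du(0)=0.
\]
It satisfies $\tr(AD^2w)=0$, where $A=(F_{ij}(-Dw,1))_{i,j\leq3}$ is positive definite. On $\{y_3=1\}$ we have $D^2w=E^T(D^2u)E$, where $E(v)=(v_1-y_1v_3,v_2-y_2v_3)$ is surjective. Thus
\[
 \tr(aD^2u)=0,\qquad a=EAE^T>0,
\]
and $a$ is smooth. In the coordinates $(y_1,y_2)$, the second fundamental form of $\Sigma$ is a nonzero multiple of $D^2u$.

By strong unique continuation, see \cite{HW}, either $u$ vanishes near $0$ or its Taylor series has a first nonzero homogeneous term $P$, of degree $m\geq2$. In the latter case $\tr(a(0)D^2P)=0$. After a linear change of coordinates, $P=\operatorname{Re}(cz^m)$ with $c\neq0$, and $D^2u=D^2P+O(|z|^{m-1})$. Hence $S$ has no zeros in a punctured neighborhood of $p$.

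The eigenline for the positive eigenvalue of $S$ then has index $-(m-2)/2$ at $p$. Indeed, this index is unchanged when the metric is deformed, or when the quadratic form is deformed through nondegenerate indefinite forms. It can therefore be computed from $\operatorname{Re}(cz^{m-2}dz^2)$.

Every zero of $S$ is thus either isolated or interior to the zero set. The interior of the zero set is consequently closed, and it is empty because the cone is nonflat. So there are finitely many zeros, each with $m\geq3$. The Poincar\'e--Hopf theorem for line fields gives
\[
 2-2g=-\frac12\sum_{S(p)=0}(m(p)-2),
\]
which proves the remaining assertions.
\end{proof}

\subsection{The genus inequality and the endpoint}

\begin{proof}[Proof of parts (1) and (2) of Theorem \ref{thm:threshold}]
Write $\Lambda=\Lambda(F)$, and multiply $F$ by a positive constant so that $\Id\leq B\leq\Lambda\Id$. Let $C(\Sigma)$ be stable and nonflat. Lemma \ref{lem:umbilic} gives $g\geq1$.

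On $T\Sigma$ we have $S^2=(\tr S)S-(\det S)\Id$. Since $\tr(B_TS)=0$,
\begin{equation}\label{eq:CH}
 \tr(B_TS^2)=(-\det S)\tr B_T\geq2(-\det S).
\end{equation}
The Gaussian curvature of $\Sigma$ is $1+\det S$. By the Gauss--Bonnet theorem and \eqref{eq:radial} with $\mu=1/2$,
\begin{equation}\label{eq:chain}
 2\bigl(|\Sigma|+4\pi(g-1)\bigr)=2\int_\Sigma(-\det S)\leq\int_\Sigma\tr(B_TS^2)\leq\frac14\int_\Sigma\ip{BX}X\leq\frac\Lambda4|\Sigma|.
\end{equation}
This proves \eqref{eq:genus} and shows that $\Lambda\geq8$.

Suppose that $\Lambda=8$. Then $g=1$ and equality holds throughout \eqref{eq:chain}. By Lemma \ref{lem:umbilic}, $S$ is invertible on $T\Sigma$ everywhere. Therefore
\[
 B_T=\Id,\qquad\ip{BX}X=8\qquad\text{on }\Sigma.
\]
Since $B\geq\Id$, the $1$-homogeneous function $G=F-|\cdot|$ is convex. Its Hessian at $\nu(y)$ is nonnegative and vanishes as a quadratic form on $T_y\Sigma$, so it annihilates $T_y\Sigma$. Hence $d(DG\circ\nu)=D^2G(\nu)S=0$, and $DG\circ\nu$ is a constant vector $c$.

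By convexity and homogeneity, $\widetilde G=G-\ip c\cdot$ is nonnegative and vanishes on $\nu(\Sigma)$. Its zero set $\mathcal Z$ is a closed convex cone. If $\mathcal Z$ had an interior point, it would be the closure of its interior. Then $D^2\widetilde G$ would vanish on $\nu(\Sigma)$, whereas $D^2\widetilde G(\nu)(X,X)=7$. Thus $\mathcal Z$ lies in a hyperplane $e^\perp$, for some unit vector $e$.

Differentiating $\ip\nu e=0$ and using the invertibility of $S$, we find that $e$ is orthogonal to $T\Sigma$ as well as to $\nu$. This forces $X=\pm e$ everywhere, which is impossible for an immersion. Hence $\Lambda>8$, and part (1) follows.
\end{proof}

\section{Stabilization of minimal cones and sharpness}\label{sec:construction}

In this section $X:\Sigma^{n-1}\to\Sph^n$ is a minimal immersion as in Theorem \ref{thm:realization}. Subsection \ref{sub:image} describes its Gauss image, and Subsection \ref{sub:layer} modifies the area integrand near that image. We verify stability in Subsection \ref{sub:finish}.

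\subsection{The regular part of the Gauss image}\label{sub:image}

Minimality gives $\Sigma$ a real analytic structure in which $X$ and $\nu:\Sigma\to\Sph^n$ are analytic. Let $d\leq n-1$ be the maximal rank of $d\nu$, and set
\[
 K=\nu(\Sigma)\cup(-\nu(\Sigma)).
\]
Let $K_0$ be the set of points near which $K$ is an embedded $d$-dimensional analytic submanifold. It is relatively open in $K$ and invariant under the antipodal map. At a point of $K_0$, let $P$ be the orthogonal projection of $T\Sph^n$ onto the normal space of $K_0$.

\begin{lemma}\label{lem:image}
The open set $\Sigma_0=\nu^{-1}(K_0)$ has full measure in $\Sigma$. On $\Sigma_0$ we have
\begin{equation}\label{eq:P}
 PS=0,\qquad PX=X.
\end{equation}
\end{lemma}

\begin{proof}
The set $K$ is compact and subanalytic of dimension $d$. It has a finite stratification by analytic submanifolds in which the frontier of each stratum is a union of strata of smaller dimension, see \cite{BM}. Every $d$-dimensional stratum lies in $K_0$, so $\mathcal H^d(K\setminus K_0)=0$.

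The rank of $d\nu$ equals $d$ outside a proper analytic subset of $\Sigma$. Near a point of rank $d$, the map $\nu$ is a submersion onto a $d$-dimensional submanifold. The preimage of $K\setminus K_0$ therefore has measure zero.

On $\Sigma_0$, the image of $S=d\nu$ is tangent to $K_0$, which gives $PS=0$. At points of rank $d$ we have $T_\nu K_0=S(T\Sigma)\subset T\Sigma$. Thus $X$, which is tangent to $\Sph^n$ at $\nu$, is normal to $K_0$. These points are dense, so $PX=X$ throughout $\Sigma_0$.
\end{proof}

\subsection{Modification of the integrand}\label{sub:layer}

\begin{lemma}\label{lem:layer}
Let $\chi\in C_c^\infty(K_0)$ be even with $0\leq\chi\leq1$, extended by zero to $K$. Given $1<b<\Lambda$, $1\leq p<\infty$ and $\varepsilon>0$, there is an even elliptic integrand $F$ such that $\Lambda(F)<\Lambda$, $\|F-1\|_{W^{2,p}(\Sph^n)}<\varepsilon$, and
\begin{equation}\label{eq:BonK}
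 B=\Id+(b-1)\chi P\qquad\text{on }K.
\end{equation}
\end{lemma}

\begin{proof}
Choose a symmetric, relatively compact open set $K_1\subset K_0$ containing $\supp\chi$. For small $\delta_0>0$, the normal exponential map sends the normal vectors over $K_1$ of length less than $\delta_0$ diffeomorphically onto an open set $\mathcal T$ with $\mathcal T\cap K=K_1$. We write points of $\mathcal T$ as $(y,v)$, with $y\in K_1$ and $v$ normal to $K_1$ at $y$.

Fix a smooth function $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $0<\eta<1$ and $0<\delta<\delta_0$, define
\[
 h(s)=\frac{s^2}2\,\zeta\Bigl(\eta\log\frac s\delta\Bigr),\qquad H(y,v)=\chi(y)h(|v|).
\]
We have $h(s)=s^2/2$ near $0$ and $h(s)=0$ for $s\geq\delta$. Hence $H$ extends by zero to a smooth, even, nonnegative function on $\Sph^n$ with compact support in $\mathcal T$. On $K$,
\begin{equation}\label{eq:jet}
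 H=0,\qquad dH=0,\qquad\Hess H=\chi P.
\end{equation}

The eigenvalues of the Euclidean Hessian of $v\mapsto h(|v|)$ are among
\[
 \frac{h'}s=\zeta+\frac\eta2\zeta',\qquad h''=\zeta+\frac{3\eta}2\zeta'+\frac{\eta^2}2\zeta'',
\]
and so lie in $[-C\eta,1+C\eta]$. Here and below $C$ is independent of $\eta$ and $\delta$. Cover $\supp\chi$ by finitely many Fermi charts defined by orthonormal normal frames. In each chart the metric is $g_{K_0}+|dv|^2+O(|v|)$ and the Christoffel symbols are bounded. The function $H$, its first derivatives, and all its second derivatives involving $y$ are $O(\delta)$. It follows that
\begin{equation}\label{eq:Hbounds}
 -C(\eta+\delta)\Id\leq\Hess H+H\Id\leq\bigl(1+C(\eta+\delta)\bigr)\Id\qquad\text{on }\Sph^n.
\end{equation}

Now put
\[
 F(\xi)=|\xi|\bigl(1+(b-1)H(\xi/|\xi|)\bigr).
\]
Equations \eqref{eq:B} and \eqref{eq:jet} give \eqref{eq:BonK}. By \eqref{eq:Hbounds}, all eigenvalues of $B$ lie in $[1-C(\eta+\delta),\,b+C(\eta+\delta)]$. Thus $F$ is elliptic with $\Lambda(F)<\Lambda$ when $\eta$ and $\delta$ are small. Finally, $H$ is uniformly bounded in $C^2$ and its support has volume $O(\delta^{n-d})$. Since $d<n$, decreasing $\delta$ makes $\|F-1\|_{W^{2,p}}$ as small as required.
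\end{proof}

\subsection{Strict stability and completion of the proofs}\label{sub:finish}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
Choose $b\in(1,\Lambda)$ with $\mu^2b>\lambda(\Sigma)$. By \eqref{eq:lambda} and the boundedness of $S$, there is $c>0$ such that
\[
 \int_\Sigma|\nabla f|^2+(\mu^2b-|S|^2)f^2\geq2c\|f\|_{W^{1,2}}^2\qquad\text{for all }f\in W^{1,2}(\Sigma).
\]
For a sufficiently large finite exponent $q$, the H\"older and Sobolev inequalities give
\[
 \int_\Sigma(1-\chi\circ\nu)f^2\leq C\|1-\chi\circ\nu\|_{L^q}\|f\|_{W^{1,2}}^2.
\]
By Lemma \ref{lem:image}, the $L^q$ norm tends to zero as $\chi$ runs through even cutoffs exhausting $K_0$. We may therefore fix $\chi$ so that $\beta=1+(b-1)\chi\circ\nu$ satisfies
\begin{equation}\label{eq:coercive}
 \int_\Sigma|\nabla f|^2+(\mu^2\beta-|S|^2)f^2\geq c\int_\Sigma f^2.
\end{equation}

Let $F$ be the integrand given by Lemma \ref{lem:layer} for this $\chi$. By \eqref{eq:P} and \eqref{eq:BonK}, we have $BS=S$ on all of $\Sigma$. This includes $\Sigma\setminus\Sigma_0$, where $B=\Id$. Thus
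\[
 \tr(BS)=\tr S=0,\qquad\tr(BS^2)=|S|^2,
\]
and $C(\Sigma)$ is $F$-minimal. Since $P$ is an orthogonal projection fixing $X$,
\[
 \ip{Bv_\psi}{v_\psi}\geq|\nabla_\Sigma\psi|^2+\beta(\psi_t-\mu\psi)^2.
\]
The function $\beta$ is independent of $t$, so the term $\beta\psi\psi_t$ integrates to zero. From \eqref{eq:coneQ} and \eqref{eq:coercive} we conclude that
\[
 Q_F(\varphi)\geq\int_\R\int_\Sigma\beta\psi_t^2+|\nabla_\Sigma\psi|^2+(\mu^2\beta-|S|^2)\psi^2\geq c\int_{C(\Sigma)}\frac{\varphi^2}{r^2}.\qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:threshold}]
The Clifford torus has $|S|^2\equiv2$, so $\lambda(\Sigma)=2$. For $n=3$, Theorem \ref{thm:realization} applies to every $\Lambda>8$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curvature}]
Suppose that \eqref{eq:curvature} fails along a sequence of hypersurfaces. On each, choose a point maximizing $|S|\dist(\cdot,\partial M)$ and rescale so that $|S|=1$ there. The rescaled hypersurfaces have $|S|\leq2$ on intrinsic balls whose radii tend to infinity. Since $F$ is now fixed and smooth, Schauder estimates give smooth subsequential convergence to a complete two-sided stable $F$-minimal immersion with $|S|=1$ at the base point. This contradicts Theorem \ref{thm:bernstein}.

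For the last assertion, take a Lawson surface $\Sigma$ of the given genus and fix $\Lambda>\max\{1,4\lambda(\Sigma)\}$. Theorem \ref{thm:realization}, with $p$ large and $\varepsilon$ small, gives an integrand satisfying \eqref{eq:hyp} for which $C(\Sigma)$ is strictly stable. Smooth properly embedded stable hypersurfaces in the unit ball have uniformly bounded curvature near the origin by \eqref{eq:curvature}. If they converged to the closed cone, that cone would contain a smooth $3$-dimensional disk through the origin. By dilation invariance it would contain the tangent hyperplane of this disk, and $\Sigma$ would contain a great sphere. This is impossible for a connected embedded surface of positive genus.
\end{proof}

\end{document}
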